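\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title[Weyl laws with rough potentials and boundaries]{Weyl laws for Schr\"odinger operators with rough potentials on compact manifolds with Lipschitz boundary}
\author{Claude}
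\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl law with remainder $O(\la^{n-1})$ for $-\Delta_g+V$ on compact manifolds with Lipschitz boundary, and the two-term law when the boundary is smooth and periodic billiards have measure zero. The potential may be any real distribution such that $-\Delta_g+tV$ is bounded below for some $t>1$. One can take $t=1$ if $n=2$, but not if $n\ge3$. We also determine exactly which nonintegrable positive parts are allowed. These results extend theorems of Huang, Wang and Zhang, and for $V=0$ they remove the logarithm from Courant's remainder estimate. The proof rests on a weak trace class bound for the resolvent and a comparison with first order operators.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$, and let $M\subset X$ be the closure of a domain with Lipschitz boundary. Every smooth compact manifold with boundary arises in this way. Impose the Dirichlet or the Neumann condition, and let $N^0(\la)$ be the number of eigenvalues of $-\Delta_g$ on $M$ below $\la^2$. Put $c_0=(2\pi)^{-n}\omega_n$, where $\omega_n$ is the volume of the Euclidean unit ball.

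If $\partial M$ is smooth, then $N=N^0$ obeys the sharp Weyl law
\begin{equation}\label{one}
N(\la)=c_0|M|\la^n+O(\la^{n-1}).
\end{equation}
See H\"ormander \cite{Ho} for closed manifolds and Seeley \cite{Se1,Se2} for the boundary case. Suppose in addition that
\begin{equation}\label{bill}
\text{the periodic billiard trajectories form a null set.}
\end{equation}
Then Ivrii's theorem \cite{Iv} gives
\begin{equation}\label{two}
N(\la)=c_0|M|\la^n\mp\tfrac14(2\pi)^{1-n}\omega_{n-1}|\partial M|\la^{n-1}+o(\la^{n-1}),
\end{equation}
with the upper sign in the Dirichlet case. See also Duistermaat--Guillemin \cite{DG} and Melrose \cite{Me}.

For Lipschitz domains, the bracketing method of Courant \cite{Co} gives the remainder $O(\la^{n-1}\log\la)$; see Netrusov--Safarov \cite{NS} and Jiang--Lin \cite{JL}. Ivrii \cite{Iv2} obtained sharp remainders under weakened smoothness assumptions, and Frank--Larson \cite{FL} proved two-term asymptotics for Riesz means on Lipschitz domains. Recently Tang--Wang \cite{TW} announced P\'olya's inequality for simply connected planar domains, which gives one half of \eqref{one} for the Dirichlet problem there. Baur \cite{Ba} expressed the remainder on rectifiable Jordan domains as a sum of eigenphases. To our knowledge, \eqref{one} has not been proved before for general Lipschitz domains, even when $V=0$.

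\subsection{Schr\"odinger operators}
Let $V$ be a real distribution on $M$, that is, a real continuous linear functional on $C^\infty(M)$. Put
\[q_V(u)=\int_M|\nabla u|^2dx+\langle V,|u|^2\rangle .\]
Our assumption is
\begin{equation}\label{H}
q_{tV}(u)\ge-C\|u\|^2\ \text{ on }C^\infty(M),\quad\text{for some }\begin{cases}t>1,&n\ge3,\\ t\ge1,&n=2.\end{cases}
\end{equation}
The index $\ind q$ of a quadratic form is the supremum of the dimensions of the subspaces on which it is negative definite. We define
\[N_V(\la)=\ind\big(q_V-\la^2\|\cdot\|^2\big),\]
where the test space is $C_c^\infty(M\setminus\partial M)$ in the Dirichlet case and $C^\infty(M)$ in the Neumann case. If $q_V$ is closable, then by the min-max principle $N_V(\la)$ counts the eigenvalues of $-\Delta_g+V$ below $\la^2$. The Robin problem with a bounded coefficient $\sigma\ge0$ is the Neumann problem for $V+\sigma\,dS$, which again satisfies \eqref{H}. So it needs no separate treatment.

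Condition \eqref{H} holds if $V\in L^1$ and $V^-=\max(-V,0)$ is form bounded on $H^1(M)$ with relative bound less than one. This covers $V^-$ in the Kato class. For $n\ge3$ it also covers $V^-\in L^{n/2}$, and interior singularities $-c\,d_g(x,x_0)^{-2}$ with $c<(n-2)^2/4$. Further examples are surface measures of either sign, and $\dv F$ with $F\in L^p$, $p>n$.

\subsection{Known estimates}
Besides \eqref{one} on closed manifolds, Ivrii's theorem and the standard pseudodifferential calculus, we use two estimates. First, on a closed manifold, or on one with smooth boundary and Dirichlet or Neumann condition, the heat kernel satisfies
\begin{equation}\label{heat}
|p_s(x,y)|+s^{1/2}|\nabla_xp_s(x,y)|\ls s^{-n/2}e^{-cd_g(x,y)^2/s},\qquad0<s\le1.
\end{equation}
See \cite{Gr}. The gradient bound follows from the bound for $p_s$ by local parabolic estimates.

Second, let $\|T\|_1$ be the trace norm, and let $\|T\|_{1,\infty}=\sup_j js_j(T)$, where $s_j(T)$ are the singular values. This is a quasi-norm, and $\|T\|_{1,\infty}\le\|T\|_1$. If $(P_k)_{k\in\mathbb Z}$ are mutually orthogonal projections, then
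\begin{equation}\label{tri}
\Big\|\sum_{k<l}P_lTP_k\Big\|_{1,\infty}\le C\|T\|_1
\end{equation}
with an absolute constant. This weak type bound for triangular truncation goes back to Matsaev and Gohberg--Krein; see \cite[Chapter III]{GK} and \cite{DDPS}.

\subsection{Main results}
\begin{theorem}\label{thm1}
Let $\partial M$ be Lipschitz and let $V$ satisfy \eqref{H}. Under the Dirichlet, Neumann or Robin condition,
\[N_V(\la)=c_0|M|\la^n+O(\la^{n-1}).\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $\partial M$ be smooth and let $V$ satisfy \eqref{H}. For every $\eps>0$,
\begin{equation}\label{comp}
N^0(\la-\eps)-o(\la^{n-1})\le N_V(\la)\le N^0(\la+\eps)+o(\la^{n-1}).
\end{equation}
In particular, if \eqref{bill} holds, then $N_V$ satisfies \eqref{two}.
\end{theorem}

In dimension two, therefore, semiboundedness is the only requirement on $V$. In higher dimensions it is not enough.

\begin{theorem}\label{thm3}
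Let $n\ge3$ and $1\le p<n/2$. There is $V\in L^p(M)$ such that $q_V$ is nonnegative and closable on $C^\infty(M)$, and $e^{c\la}\le N_V(\la)<\infty$ for all large $\la$, under both the Dirichlet and the Neumann condition.
\end{theorem}

The positive part of the potential need not be integrable. Let $V:M\to(-\infty,\infty]$ be measurable, and put $W=V^+$ and $d(x)=\dist(x,\partial M)$. We now define $N_V$ using the functions in $H^1_0(M)$ or $H^1(M)$ with $\int W|u|^2<\infty$. Let $W_\la=W\1_{\{d>1/\la\}}$ in the Dirichlet case and $W_\la=W$ in the Neumann case, and set
\begin{equation}\label{K}
\K(\la)=\min_{\phi\in H^1(M)}\int_M\big(|\nabla\phi|^2+W_\la|\phi|^2+\la^2|1-\phi|^2\big)dx .
\end{equation}

\begin{theorem}\label{thm4}
Suppose that $V^-$ is form bounded on $H^1(M)$ with relative bound less than one. Impose the Dirichlet or the Neumann condition.
\begin{enumerate}
\item[(i)] $N_V$ satisfies \eqref{one} if and only if $\K(\la)=O(\la)$.
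\item[(ii)] If $\partial M$ is smooth and \eqref{bill} holds, then $N_V$ satisfies \eqref{two} if and only if $\K(\la)=o(\la)$.
\end{enumerate}
\end{theorem}

Note that $\K(\la)\le\int W$. As an example, let $V=\dist(\cdot,\Sigma)^{-\alpha}$, where $\Sigma$ is a closed interior submanifold of codimension $k$. Then \eqref{one} holds exactly when $\alpha\le2k$, whereas $V\in L^1$ only for $\alpha<k$. To see this, test \eqref{K} with a cutoff at distance $\la^{-1/k}$ from $\Sigma$, and for the converse use $\K(\la)\ge\frac12\la^2|\{W_\la\ge\la^2\}|$.

The closest earlier work is that of Huang--Wang--Zhang \cite{HWZ}. They proved \eqref{one} and \eqref{two} for smooth $\partial M$ and $V\in L^1$ with $V^-$ in the Kato class. This followed Huang--Sogge \cite{HS} on closed manifolds and Frank--Sabin \cite{FS} in dimension three; see \cite{HZ} for pointwise laws. The proof in \cite{HWZ} needs Gaussian bounds for the heat kernel of $-\Delta_g+V$, which can fail under \eqref{H}. We do not remove \eqref{bill}, and we make no two-term claim for Lipschitz boundaries. Also, \eqref{H} is tested on all of $C^\infty(M)$ even in the Dirichlet case, which excludes $V=-cd^{-2}$ with $c>0$.

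Our argument is variational, and it avoids the logarithm in two places. The resolvent is microlocally a triangular truncation of a trace class operator, so \eqref{tri} and the Birman--Schwinger principle control perturbations that are small in $L^1$. To handle the boundary, we deform the symbol inside the domain, one small piece of phase space at a time. Each deformation is transferred to a first order operator, whose eigenvalues are counted by the determinant of its monodromy.

Several ingredients are borrowed. Factoring the symbol to obtain an evolution in one coordinate is familiar from \cite{KTZ}, and passing to the double from \cite{SS}. Lemma \ref{ric} is a version of the Riccati criterion for positivity; compare \cite{JMV}. The transfer step imitates excision in index theory. A different monodromy, attached to a planar boundary curve, is used to count eigenvalues in \cite{TW,Ba}.

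\subsection{Paper structure}
Section 2 derives Theorems \ref{thm1} and \ref{thm2} from a perturbation estimate and a boundary estimate. These are proved in Sections 3 and 4. Section 5 contains the proofs of Theorems \ref{thm3} and \ref{thm4}.

\subsection{Notations}
We put $h=1/\la$, $D=-i\partial$, and
\[Q(u)=\|h\nabla u\|^2-\|u\|^2,\]
where $\|\cdot\|$ is the $L^2$ norm. Constants in $\ls$ and $O(\cdot)$ are independent of $\la$, which is taken large. Indices are compared by the following remark: if $T$ is linear and $\tilde q(Tu)\le q(u)$ for all $u$, then $\ind q\le\ind\tilde q$.

\section{Main argument}
Let $Y$ be either $X$, or $M$ in the case that $\partial M$ is smooth. Let $H=-\Delta_g$ on $Y$, with the Dirichlet or Neumann condition if $Y=M$, and let $N_Y$ be its counting function. Denote by $E_L$ the span of the eigenfunctions with eigenvalue at most $L^2\la^2$. For a finite measure $\nu\ge0$ on $Y$, put
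\[r_\nu(u)=\int_Y\big(|u|^2+|h\nabla u|^2\big)d\nu .\]

\begin{prop}[Perturbation estimate]\label{pert}
Fix $L\ge2$ and $0<\eps\le1$. There is $C=C(Y,L,\eps)$ such that, for all $\nu$,
\begin{align*}
\ind_{E_L}(Q+r_\nu)&\ge N_Y(\la-\eps)-C\la^n\nu(Y),\\
\ind_{E_L}(Q-r_\nu)&\le N_Y(\la+\eps)+C\la^n\nu(Y).
\end{align*}
\end{prop}

\begin{prop}[Boundary estimate]\label{bdry}
Let $\Omega\subset X$ be open, and suppose that $S=\partial\Omega$ satisfies
\begin{equation}\label{mink}
|\{x\in X:\dist(x,S)<r\}|\le Cr,\qquad r>0 .
\end{equation}
Then the Dirichlet counting function of $\Omega$ is $N_\Omega(\la)=c_0|\Omega|\la^n+O(\la^{n-1})$.
\end{prop}

We assume these two propositions in the rest of this section.

\subsection{The structure of the potential}
\begin{lemma}\label{ric}
Under \eqref{H} there are a real vector field $F\in L^2(M)$, a finite measure $\mu\ge0$ on $M$ and $C_0\ge0$ such that
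\begin{equation}\label{rep}
q_V(u)=\|\D u\|^2+\int|u|^2d\mu-C_0\|u\|^2,\qquad \D u=\big(\nabla u-Fu,\ \sqrt{t-1}\,Fu\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the set of real linear functionals $T$ on $C^\infty(M)$ for which some $G\in L^2$ satisfies
\[\langle T,f\rangle\ge\int(|G|^2f-G\cdot\nabla f)dx\quad\text{for all }f\ge0 .\]
This set is convex. It is closed under pointwise convergence, because $\|G\|^2\le\langle T,1\rangle$ and the integral is weakly lower semicontinuous in $G$.

Let $T=tV+C$, with $C\ge0$ as in \eqref{H}. If $T\notin\mathcal C$, the Hahn--Banach theorem gives $f$ with $\langle T,f\rangle<\inf_{\mathcal C}\langle\cdot,f\rangle$. Since $\mathcal C$ contains all positive point masses, $f\ge0$. Taking $G=\nabla f/(2(f+\delta))$ and using \eqref{H}, we get
\[\inf_{\mathcal C}\langle\cdot,f\rangle\le-\|\nabla\sqrt{f+\delta}\|^2\le\langle T,f+\delta\rangle .\]
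This is a contradiction as $\delta\to0$. So $T\in\mathcal C$. The difference of the two sides in the defining inequality is a positive functional, hence a measure, which we call $t\mu$. Now take $F=G/t$ and $C_0=C/t$.
\end{proof}

Formula \eqref{rep} extends $q_V$ to Lipschitz functions. These are uniform limits of smooth functions whose gradients converge boundedly almost everywhere. So we may compute $N_V$ on Lipschitz functions, vanishing on $\partial M$ in the Dirichlet case. We extend $F$ and $\mu$ by zero to $X$.

For small $\ell$, each of $M$ and $X$ can be covered with bounded overlap by cells $G$ that are uniformly bi-Lipschitz images of a cube of side $\ell$. Choose $\psi_G$ compactly supported in the interior of $G$, with $\int\psi_G=1$ and $|\psi_G|+\ell|\nabla\psi_G|\ls\ell^{-n}$. We claim that
\begin{equation}\label{poin}
\|u\|_{L^2(G)}^2\ls\ell^2\|\D u\|_{L^2(G)}^2+\ell^n|\langle u,\psi_G\rangle|^2 .
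\end{equation}
If $t>1$, this is Poincar\'e's inequality, since $|\D u|^2\ge(1-1/t)|\nabla u|^2$. If $n=2$, the Sobolev--Poincar\'e inequality gives
\[\|u-\langle u,\psi_G\rangle\|_{L^2(G)}\ls\|\nabla u\|_{L^1(G)}\ls\ell\|\D u\|_{L^2(G)}+\|F\|_{L^2(G)}\|u\|_{L^2(G)} .\]
The last term can be absorbed, as $\sup_G\|F\|_{L^2(G)}\to0$ when $\ell\to0$.

Next, let $F_h$ be smooth vector fields, compactly supported in the interior of $Y$, that tend to $F$ in $L^1$ so slowly that $h\|\dv F_h\|_{L^1}\to0$. Put $w_F=h^2|\dv F_h|+h|F-F_h|$. Integrating by parts in the term with $F_h$, we get for smooth $u$
\begin{equation}\label{cross}
2h^2|\re\langle\nabla u,Fu\rangle|\le r_{w_Fdx}(u),\qquad\int w_F\,dx=o(h).
\end{equation}

\begin{lemma}\label{upper}
Let $0\le w\le4$, where $w$ may depend on $h$, and put
\[Q_w(u)=h^2\|\D u\|^2-\int(1+w)|u|^2dx .\]
On the Lipschitz functions in the form domain of $H$, and for fixed $0<\eps\le1$,
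\[\ind Q_w\le N_Y(\la+\eps)+C_\eps\la^n\int w\,dx+o(\la^{n-1}).\]
\end{lemma}
\begin{proof}
Write $u=u_1+u_2$ with $u_1\in E_L$ and $u_2\perp E_L$. Since $\langle\nabla u_1,\nabla u_2\rangle=0$,
\begin{align*}
\|\D u\|^2&=\|\nabla u_1\|^2-2\re\langle\nabla u_1,Fu\rangle+\big\|\D u_2+(-Fu_1,\sqrt{t-1}Fu_1)\big\|^2\\
&\ge\|\nabla u_1\|^2-2\re\langle\nabla u_1,Fu\rangle+\tfrac12\|\D u_2\|^2-t\|Fu_1\|^2 .
\end{align*}
We use \eqref{cross} for $u_1$, together with
\[2h^2|\langle\nabla u_1,Fu_2\rangle|\le\|u_2\|^2+\int h^2|F|^2|h\nabla u_1|^2dx\]
and $w|u|^2\le2w|u_1|^2+8|u_2|^2$. With $\nu=(w_F+th^2|F|^2+2w)dx$, this gives
\begin{equation}\label{split}
Q_w(u)\ge Q(u_1)-r_\nu(u_1)+\tfrac12h^2\|\D u_2\|^2-10\|u_2\|^2 .
\end{equation}
For $f=\sum_G\ell^n\langle u_2,\psi_G\rangle\psi_G$ we have $|\langle u_2,f\rangle|\le(L\la)^{-1}\|u_2\|\,\|\nabla f\|$. Hence
\[\sum_G\ell^n|\langle u_2,\psi_G\rangle|^2\ls(L\la\ell)^{-2}\|u_2\|^2 .\]
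Summing \eqref{poin} with $\ell=L^{-1/2}h$ gives $L\|u_2\|^2\ls h^2\|\D u_2\|^2+\|u_2\|^2$. So for a large fixed $L$, the last two terms in \eqref{split} have a nonnegative sum. Thus $\ind Q_w\le\ind_{E_L}(Q-r_\nu)$, and Proposition \ref{pert} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Take $Y=M$. The upper bound in \eqref{comp} follows from \eqref{rep} and Lemma \ref{upper} with $w=C_0h^2$. For $u\in E_2$, \eqref{rep} and \eqref{cross} give
\[h^2q_V(u)-\|u\|^2\le Q(u)+r_\nu(u),\qquad\nu=(w_F+th^2|F|^2)dx+h^2\mu .\]
Since $\nu(M)=o(h)$, Proposition \ref{pert} gives the lower bound. Under \eqref{bill}, insert Ivrii's formula for $N^0$ in \eqref{comp} and let $\eps\to0$. \qed

\subsection{Proof of Theorem \ref{thm1}}
Take $Y=X$, and let $M'=X\setminus M$. By Proposition \ref{bdry} for $M'$ and \eqref{one} for $X$, it suffices to show that
\begin{equation}\label{glue}
N_X(\la-1)-C\la^{n-1}\le N_V(\la)+N_{M'}(\la)\le N_X(\la+1)+C\la^{n-1}.
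\end{equation}
Let $\zeta=\min\{1,(\la d-1)_+\}$. For $u\in E_2$, the function $\zeta u$ vanishes near $\partial M$, and
\[h^2q_V(\zeta u|_M)+\|h\nabla(\zeta u)\|_{L^2(M')}^2-\|\zeta u\|^2\le Q(u)+r_\nu(u),\]
where $\nu=C(\1_{\{d<2h\}}+h|F|+h^2|F|^2)dx+h^2\mu$. This measure has mass $O(h)$, so Proposition \ref{pert} gives the lower bound in \eqref{glue}.

For the upper bound, put $\zeta_1=\sin(\pi\zeta/2)$, $\zeta_2=\cos(\pi\zeta/2)$ and $w=3\cdot\1_{\{d<2h\}}+C_0h^2$. For Lipschitz $u$ on $M$ we have
\[|\D(\zeta_1u)|^2+|\D(\zeta_2u)|^2=|\D u|^2+\tfrac{\pi^2}4|\nabla\zeta|^2|u|^2 .\]
Hence, with integrals over $M$,
\[h^2q_V(u)-\|u\|^2\ge Q_w(\zeta_1u)+Q_w(\zeta_2u).\]
Cover $M$ by cells of size $\ell=ch$, with $c$ small. By \eqref{poin}, $Q_w(\zeta_2u)\ge0$ whenever $\langle\zeta_2u,\psi_G\rangle=0$ for all cells meeting $\{d\le2h\}$. These are $O(\la^{n-1})$ linear conditions on $u$. If they hold and $u'\in C_c^\infty(M')$, then on $X$
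\[Q_w(\zeta_1u+u')\le h^2q_V(u)-\|u\|^2+Q(u').\]
Since $\int w=O(h)$, Lemma \ref{upper} completes the proof of \eqref{glue}. \qed

\section{Proof of the perturbation estimate}
Put $A=h^2H-1$ and $R=(A-ih)^{-1}$. Let $(\mathcal A,\nu)$ be a finite measure space. We consider measurable families of functions $f_\alpha$ and points $y_\alpha$, $\alpha\in\mathcal A$, such that
\begin{equation}\label{atom}
|f_\alpha(x)|\ls h^{-n}\big(1+d_g(x,y_\alpha)/h\big)^{-n-2}.
\end{equation}
In particular, $\|f_\alpha\|\ls h^{-n/2}$. We identify kernels on $\mathcal A\times\mathcal A$ with operators on $L^2(\nu)$. For vectors $v_\alpha,v'_\beta$ in a Hilbert space, the kernel $\langle v_\alpha,v'_\beta\rangle$ is a product of two Hilbert--Schmidt operators, so
\begin{equation}\label{HS}
\big\|\langle v_\alpha,v'_\beta\rangle\big\|_1\le\Big(\int\|v_\alpha\|^2d\nu\Big)^{1/2}\Big(\int\|v'_\beta\|^2d\nu\Big)^{1/2}.
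\end{equation}

\begin{prop}\label{weak}
For every family satisfying \eqref{atom} on $Y$,
\[\|Rf_\alpha\|^2\ls h^{-n-1},\qquad\big\|\langle Rf_\alpha,f_\beta\rangle\big\|_{1,\infty}\ls h^{-n}\nu(\mathcal A).\]
\end{prop}

\subsection{Reduction to Proposition \ref{weak}}
On $E_L$, define $A_\pm$ by replacing the eigenvalues of $A$ in $[-\eps h,\eps h]$ by $\pm\eps h$. Then $A_\pm$ are invertible, $A_-\le A\le A_+$, and
\[\ind A_+\ge N_Y(\la-\eps),\qquad\ind A_-\le N_Y(\la+\eps).\]
Let $\mathcal A=Y\times\{0,\dots,n\}$, with the measure $\nu$ on each copy of $Y$. Let $f_{(y,0)}=p_{h^2}(y,\cdot)$, and let $f_{(y,j)}$ be the components of $h\nabla_yp_{h^2}(y,\cdot)$ in a Borel orthonormal frame. This family satisfies \eqref{atom} by \eqref{heat}. For $u\in E_L$ we have $r_\nu(u)=\|\Gamma u\|^2$, where $\Gamma u(\alpha)=\langle e^{h^2H}u,f_\alpha\rangle$.

The eigenvalues of $A_\pm+s\Gamma^*\Gamma$ are monotone in $s$. The dimension of its kernel is the multiplicity of $-1/s$ as an eigenvalue of $\Gamma A_\pm^{-1}\Gamma^*$. Letting $s$ run from $0$ to $\pm1$, we get
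\[|\ind(A_\pm\pm\Gamma^*\Gamma)-\ind A_\pm|\le\|\Gamma A_\pm^{-1}\Gamma^*\|_{1,\infty}.\]
The kernel of $\Gamma A_\pm^{-1}\Gamma^*$ is $\langle m(A)f_\alpha,f_\beta\rangle$. Here $m(s)=0$ for $s>L^2-1$, $m(s)=\pm e^{2+2s}/(\eps h)$ for $|s|\le\eps h$, and $m(s)=e^{2+2s}/s$ otherwise. For $s\ge-1$,
\[\Big|m(s)-\frac{e^2}{s-ih}\Big|\le C_{L,\eps}\Big(1+\frac h{s^2+h^2}\Big).\]
By \eqref{HS}, the operator $m(A)-e^2R$ contributes a kernel of trace norm at most
\[C\int\big(\|f_\alpha\|^2+h\|Rf_\alpha\|^2\big)d\nu\ls h^{-n}\nu(Y).\]
The contribution of $R$ is bounded by Proposition \ref{weak}. This proves Proposition \ref{pert}.

\subsection{A parametrix}
We prove Proposition \ref{weak} on closed manifolds with a Lipschitz metric. This suffices. Indeed, the double of a smooth $M$ has a Lipschitz metric in boundary normal coordinates. If $\iota$ is the reflection and $f\in L^2(M)$ is extended by zero, then the Dirichlet or Neumann resolvent of $f$ is the restriction of $R(f\mp f\circ\iota)$. So we may apply the closed case to the family consisting of all $f_\alpha$ and $f_\alpha\circ\iota$.

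Give $H^1_h$ the norm $(\|u\|^2+\|h\nabla u\|^2)^{1/2}$, and let $H_h^{-1}$ be its dual. By the spectral theorem, $R$ and $R^*$ map $H_h^{-1}$ to $H_h^1$ with norm $O(h^{-1})$.

Using a partition of unity, we may assume that the function $f=f_\alpha$ to which $R$ is applied is supported in a fixed compact subset of a chart. There $H=\rho^{-1}D_j\rho g^{jk}D_k$ with Lipschitz coefficients. Put $a=g^{jk}\xi_j\xi_k-1$. Let $b(x,\xi)$ have compact $x$-support in the chart, with
\[|\partial_\xi^\gamma b|+|\nabla_x\partial_\xi^\gamma b|\ls(1+|\xi|)^{-2-|\gamma|}.\]
A symbol of order $-1$ that is merely bounded in $x$ has a kernel dominated by $h^{-n}k((x-y)/h)$ with $k\in L^1$, so it gives a bounded operator on $L^2$. Apply the identity $hD_j\,b(x,hD)=(\xi_jb)(x,hD)+h(D_jb)(x,hD)$ first to $b$ and then to $\rho g^{jk}\xi_kb$. We obtain
\begin{equation}\label{calc}
\|b(x,hD)v\|_{H^1_h}\ls\|v\|,\qquad\|A\,b(x,hD)v-(ab)(x,hD)v\|_{H^{-1}_h}\ls h\|v\| .
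\end{equation}

Choose a smooth cutoff $\theta(x)$ in the chart that equals one on the supports of the $f$'s. Write $\theta=\chi_0+\dots+\chi_J$, where $\chi_0(x,\xi)$ vanishes near $\{a=0\}$, and $\chi_1,\dots,\chi_J$ are smooth with small compact supports near points of $\{a=0\}$. Then $f=\sum_j\chi_j(x,hD)f$. We set $u_0=(\chi_0/a)(x,hD)f$.

Fix $j\ge1$. Since $\partial_\xi a\ne0$ on $\{a=0\}$, after relabeling the coordinates we have
\[a=\sigma(x,\xi)\big(\xi_1-\phi(x,\xi')\big)\quad\text{near }\supp\chi_j,\qquad\sigma\neq0 .\]
Here $\sigma$ and $\phi$ are real and smooth in $\xi$, and all their $\xi$-derivatives are Lipschitz in $x$. We cut off $\phi$ so that it has compact support. Let $\Phi(x_1)$ be the self-adjoint part of $\phi(x,hD')$ on $L^2(\R^{n-1})$. Freezing the coefficients in the kernels and applying Schur's test gives $\Phi=\phi(x,hD')+O(h)$ and
\begin{equation}\label{fact}
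\big(\chi_j(\xi_1-\phi)\big)(x,hD)=\chi_j(x,hD)(hD_1-\Phi)+O_{L^2\to L^2}(h).
\end{equation}
Let $U(s)$ be the unitary solution of $hD_sU=\Phi(s)U$ with $U(0)=I$. Let $\eta\in C_c^\infty(\R)$ equal one on the $x_1$-projection of $\supp\theta$. Define
\[v(x_1)=\frac ih\,\eta(x_1)U(x_1)\int_{-\infty}^{x_1}U(s)^*f(s,\cdot)\,ds,\qquad u_j=(\chi_j/\sigma)(x,hD)v .\]
By \eqref{atom}, $\int\|f(s,\cdot)\|ds\ls h^{(1-n)/2}$. Hence $\|v\|\ls h^{-(n+1)/2}$ and $\|(hD_1-\Phi)v-f\|\ls h^{(1-n)/2}$. By \eqref{calc} and \eqref{fact}, the function $u_\alpha=\sum_{j\ge0}u_j$ and the error $z_\alpha=(A-ih)u_\alpha-f_\alpha$ satisfy
\[\|u_\alpha\|_{H^1_h}\ls h^{-(n+1)/2},\qquad\|z_\alpha\|_{H_h^{-1}}\ls h^{(1-n)/2}.\]
Since $Rf_\alpha=u_\alpha-Rz_\alpha$, we get $\|Rf_\alpha\|_{H_h^1}\ls h^{-(n+1)/2}$. This holds for every family \eqref{atom}, and it proves the first estimate of Proposition \ref{weak}. By complex conjugation, the same bound holds for $R^*$.

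\subsection{The triangular part}
By \eqref{HS}, the kernels $\langle Rz_\alpha,f_\beta\rangle=\langle z_\alpha,R^*f_\beta\rangle$ and $\langle u_{0,\alpha},f_\beta\rangle$ have trace norm $O(h^{-n}\nu(\mathcal A))$. For $j\ge1$ we have
\begin{equation}\label{volt}
\langle u_{j,\alpha},f_\beta\rangle=\frac ih\iint_{s<s'}\langle G_\alpha(s),G'_\beta(s')\rangle\,ds\,ds',
\end{equation}
where
\[G_\alpha(s)=U(s)^*f_\alpha(s,\cdot),\qquad G'_\beta(s)=\eta(s)U(s)^*\big[(\chi_j/\sigma)(x,hD)^*\rho f_\beta\big](s,\cdot).\]
The function in brackets satisfies the Euclidean form of \eqref{atom}, centered at a point of $\supp\theta$ nearest to $y_\beta$. Let $I_k=[kh,(k+1)h)$. Since $U$ is unitary, there are integers $k_\alpha$ such that
\[\|G_\alpha(s)\|+\|G'_\alpha(s)\|\ls h^{-(n+1)/2}c_{\alpha k}^2\quad\text{for }s\in I_k,\qquad c_{\alpha k}=(1+|k-k_\alpha|)^{-1}.\]

Consider first the part of \eqref{volt} in which $s$ and $s'$ lie in the same $I_k$. It equals $ih^{-1}\langle\mathcal VG_\alpha,G'_\beta\rangle_{L^2(\R^n)}$, where $\mathcal V$ is integration from the left endpoint of each interval. Since $\|\mathcal V\|\le h$, its trace norm is $O(h^{-n}\nu(\mathcal A))$ by \eqref{HS}. The remaining part is
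\[\frac ih\sum_{k<l}c_{\alpha k}\langle v_{\alpha k},v'_{\beta l}\rangle c_{\beta l},\qquad v_{\alpha k}=c_{\alpha k}^{-1}\int_{I_k}G_\alpha,\quad v'_{\beta l}=c_{\beta l}^{-1}\int_{I_l}G'_\beta .\]
We have $\sum_k(\|v_{\alpha k}\|^2+\|v'_{\alpha k}\|^2)\ls h^{1-n}$. So the kernel $\langle v_{\alpha k},v'_{\beta l}\rangle$ has trace norm $O(h^{1-n}\nu(\mathcal A))$ on $L^2(\mathcal A\times\mathbb Z)$. By \eqref{tri}, its truncation to $k<l$ obeys the same bound in $\|\cdot\|_{1,\infty}$. The map $\varphi(\alpha)\mapsto c_{\alpha k}\varphi(\alpha)$ is bounded from $L^2(\mathcal A)$ to $L^2(\mathcal A\times\mathbb Z)$. Hence the remaining part has quasi-norm $O(h^{-n}\nu(\mathcal A))$. The number of terms is bounded, so Proposition \ref{weak} follows. \qed

\section{Proof of the boundary estimate}
\subsection{Reduction to a lower bound on the torus}
Let $\Omega'=X\setminus\overline\Omega$. By the min-max principle,
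\begin{equation}\label{brack}
N_\Omega(\la)+N_{\Omega'}(\la)\le N_X(\la)=c_0|X|\la^n+O(\la^{n-1}).
\end{equation}
Let $S$ be any closed set satisfying \eqref{mink}. Choose a smooth $0\le\zeta\le1$ that vanishes near $S$, equals one at distance at least $Ch$ from $S$, and has $|h^2\Delta_g\zeta|\ls1$. The identity $\|\nabla(\zeta u)\|^2=\int(\zeta^2|\nabla u|^2-\zeta\Delta_g\zeta\,|u|^2)$ gives
\begin{equation}\label{cut}
Q(\zeta u)\le Q(u)+C\int_{\dist(x,S)<Ch}|u|^2dx .
\end{equation}
Proposition \ref{pert} then yields
\begin{equation}\label{wall}
N_{X\setminus S}(\la)\ge c_0|X|\la^n-O(\la^{n-1}).
\end{equation}
To separate the two sides of $\partial\Omega$, we count them at different energies.

\begin{prop}\label{step}
Let $X=\T^n=(\R/2\pi\mathbb Z)^n$ with a smooth metric, and let $\Omega$ be as in Proposition \ref{bdry}. There is $\theta\in(0,1)$ such that
\[N_\Omega(\theta\la)+N_{\Omega'}(\la)\ge c_0(\theta^n|\Omega|+|\Omega'|)\la^n-O(\la^{n-1}).\]
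\end{prop}

Assume this for the moment. Together with \eqref{brack}, it gives
\[N_\Omega(\la)-N_\Omega(\theta\la)\le c_0(1-\theta^n)|\Omega|\la^n+O(\la^{n-1}).\]
Summing over $\la,\theta\la,\theta^2\la,\dots$ and using $n\ge2$, we obtain on the torus
\begin{equation}\label{ub}
N_\Omega(\la)\le c_0|\Omega|\la^n+O(\la^{n-1}).
\end{equation}

For general $X$, take a finite cover by small balls $B_i$, and let $S=\partial\Omega\cup\bigcup_i\partial B_i$. Then $X\setminus S$ is a finite disjoint union of open sets $U_j$ with $\partial U_j\subset S$, each contained in one of the balls and in one of $\Omega,\Omega'$. Each $U_j$ is isometric to a subset of a torus with a smooth metric, so it satisfies \eqref{ub}. By \eqref{wall}, each $U_j$ then satisfies the matching lower bound. Summing over $j$ gives the lower bounds for $\Omega$ and $\Omega'$, and \eqref{brack} gives the upper bounds. This proves Proposition \ref{bdry}. It remains to prove Proposition \ref{step}.

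\subsection{Symbols varying at scale $h$}
Let $\varphi_h\ge0$ be a standard mollifier of radius $h$, and let $\delta(x)$ be the flat distance to $\partial\Omega$. Put
\[\chi=\varphi_h*\1_\Omega,\qquad w=h+\varphi_h*(1+\delta/h)^{-2}.\]
Then $h\le w\ls1$, and $\int w\ls h$ by \eqref{mink}. Moreover,
\[w(x)\ls(1+|x-y|/h)^2w(y),\qquad|(h\partial)^\alpha w|+|(h\partial)^\alpha\chi|\ls w\quad(\alpha\ne0).\]
For $\mathsf m=w^j\langle\xi\rangle^k$, let $S(\mathsf m)$ be the class of $h$-dependent symbols, periodic in $x$, with $|(h\partial_x)^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\mathsf m$. Let $\Op(a)$ be the semiclassical Weyl quantization. In the variables $(x/h,\xi)$ this is the usual calculus with Planck constant one, and $\mathsf m$ is an order function uniformly in $h$. Thus $S(\mathsf m_1)\#S(\mathsf m_2)\subset S(\mathsf m_1\mathsf m_2)$, and symbols in $S(1)$ give uniformly bounded operators \cite[Chapters 4 and 5]{Zw}. (The norm on $L^2(\T^n)$ is at most the norm on $L^2(\R^n)$, by the Floquet decomposition.) We need two consequences.

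First, composing on both sides with $w^{-1/2}$ shows that
\begin{equation}\label{err}
r\in S(w)\quad\Longrightarrow\quad|\langle\Op(r)u,u\rangle|\ls\langle wu,u\rangle .
\end{equation}
Second, call $a$ \emph{admissible of order $k$} if $a(x,\xi)=\mathbf a(x,\chi(x),\xi)$, where $\mathbf a(x,s,\xi)$ is smooth on $\T^n\times[0,1]\times\R^n$, is independent of $h$, and has all derivatives $O(\langle\xi\rangle^k)$. Then $a\in S(\langle\xi\rangle^k)$ and $h\nabla_xa\in S(w\langle\xi\rangle^k)$. Each term in the integral formula for $a\#b-ab$ contains a derivative $h\partial_x$ of one of the factors. So for admissible $a,b$ of orders $k,l$,
\begin{equation}\label{prod}
a\#b-ab\in S(w\langle\xi\rangle^{k+l}).
\end{equation}
All constructions with symbols below are made smoothly in $(x,s,\xi)$, and then $s=\chi(x)$ is substituted.

\subsection{A first order model}
\begin{lemma}\label{ode}
Let $\Phi(s)$ be a smooth $2\pi$-periodic family of Hermitian $\ell\times\ell$ matrices. Let $\mathcal T_m$ be the space of $\mathbb C^\ell$-valued trigonometric polynomials of degree at most $m$. For all sufficiently large $m$,
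\[\Big|\ind_{\mathcal T_m}(D-\Phi)-m\ell-\frac1{2\pi}\int_0^{2\pi}\tr\Phi\,ds\Big|\le2\ell .\]
\end{lemma}
\begin{proof}
For $0\le\tau\le1$, let $U_\tau'=i\tau\Phi U_\tau$ and $U_\tau(0)=I$. Write the eigenvalues of the unitary matrix $U_\tau(2\pi)$ as $e^{2\pi i\vartheta_j(\tau)}$, with $\vartheta_j$ continuous and $\vartheta_j(0)=0$. Liouville's formula for the determinant gives $\sum_j\vartheta_j(1)=\frac1{2\pi}\int\tr\Phi$. The periodic eigenvalues of $D-\tau\Phi$ are the numbers $k-\vartheta_j(\tau)$, $k\in\mathbb Z$.

Let $0<|c|<1$, with $c$ not an eigenvalue of $D-\Phi$. As $\tau$ goes from $0$ to $1$, the net number of eigenvalues crossing $c$ downwards is $\sum_j(\lceil\vartheta_j(1)+c\rceil-\lceil c\rceil)$.

Let $P_m$ be the projection onto $\mathcal T_m$. Since $D$ has compact resolvent, $D-\tau P_m\Phi P_m$ tends to $D-\tau\Phi$ in the norm resolvent sense, uniformly in $\tau$. The net number of crossings, or spectral flow, is stable under such perturbations when $c$ is not an eigenvalue at the endpoints \cite{BLP}. So it is the same for both paths when $m$ is large. The truncated path is constant on $\mathcal T_m^\perp$, and $\ind_{\mathcal T_m}(D-c)=(m+\lceil c\rceil)\ell$. Therefore
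\[\ind_{\mathcal T_m}(D-\Phi-c)=m\ell+\sum_j\lceil\vartheta_j(1)+c\rceil .\]
Using one positive and one negative value of $c$ proves the lemma.
\end{proof}

Fix $\varrho>0$, and let $\mathcal H_m$ be the span of the $e^{ik\cdot x}$ with $|k_1|\le m$ and $|hk'|<\varrho$. The number $\ell$ of such $k'$ is $O(h^{1-n})$. Let $\phi(x,\xi')$ be real, admissible, and supported in $|\xi'|<\varrho$. For fixed $K$, the form of $\Op(\xi_1-\phi)+Kw$ on $\mathcal H_m$ is that of $h(D_1-\Phi(x_1))$, where $\Phi(x_1)$ is an $\ell\times\ell$ matrix. Its diagonal entries give
\[\frac1{2\pi}\int\tr\Phi\,dx_1=\frac1{(2\pi)^nh}\sum_{|hk'|<\varrho}\int_{\T^n}\big(\phi(x,hk')-Kw(x)\big)dx .\]
We replace the Riemann sum by an integral and use $\int w\ls h$. By Lemma \ref{ode}, for $m$ large depending on $h$ and $K$,
\begin{equation}\label{model}
\ind_{\mathcal H_m}\big(\Op(\xi_1-\phi)+Kw\big)=m\ell+(2\pi h)^{-n}\iint\phi\,dx\,d\xi'+O_K(h^{1-n}).
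\end{equation}
The error is uniform in $m$.

\subsection{Proof of Proposition \ref{step}}
We identify the Riemannian $L^2$ space with $L^2(dx)$ by multiplying by the square root of the density. With $p=|\xi|_g^2$, we then have $h^2H=\Op(p)+O(h^2)$ in operator norm. Call a real admissible symbol $a$ \emph{good} if, for every fixed $K\ge0$,
\[\ind_{C^\infty(\T^n)}\big(\Op(a)+Kw\big)\ge(2\pi h)^{-n}\vol\{a<0\}-O_K(h^{1-n}).\]
The symbol $p-1$ is good, by Proposition \ref{pert} and \eqref{one} for $X$.

We shall show that $p-1+\kappa\chi$ is good for small $\kappa>0$. This is enough. Indeed, by \eqref{cut} with $S=\partial\Omega$, there is $K$ such that
\[Q(\zeta u)+\kappa\|\zeta u\|^2_{L^2(\Omega)}\le\big\langle(\Op(p-1+\kappa\chi)+Kw)u,u\big\rangle .\]
The form on the left, on $C_c^\infty(\Omega)\oplus C_c^\infty(\Omega')$, has index $N_\Omega(\theta\la)+N_{\Omega'}(\la)$ with $\theta=\sqrt{1-\kappa}$. Also, $\vol\{p-1+\kappa\chi<0\}=\omega_n(\theta^n|\Omega|+|\Omega'|)+O(h)$.

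Cover $\{p=1\}$ by small open boxes $Z_1,\dots,Z_J$ with the following property. After permuting and reflecting the coordinates, $\partial_{\xi_1}p>0$ on $\overline{Z_j}$, and $p-1$ has opposite signs on the two $\xi_1$-faces of $\overline{Z_j}$. Take a partition of unity $1=\gamma_0+\dots+\gamma_J$, with $\gamma_j\in C_c^\infty(Z_j)$ for $j\ge1$ and $\gamma_0=0$ near $\{p=1\}$. Put
\[a_j=p-1+\kappa\chi\sum_{i<j}\gamma_i,\qquad0\le j\le J+1 .\]
We fix $\kappa$ small depending on these choices, and prove by induction that every $a_j$ is good.

\medskip\noindent\textbf{Case 1.} The step from $a_0$ to $a_1$.

We have $a_1=\sigma a_0$ with $\sigma=1+\kappa\chi\gamma_0/(p-1)\ge1/2$, and $\sigma^{-1/2}-1$ is admissible of order $-2$. Let $T=\Op(\sigma^{-1/2})$. By \eqref{err} and \eqref{prod}, for every $K$ there is $K'$ with
\[T^*(\Op(a_1)+Kw)T\le\Op(a_0)+K'w .\]
Since $\{a_1<0\}=\{a_0<0\}$, the symbol $a_1$ is good.

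\medskip\noindent\textbf{Case 2.} The step from $a=a_j$ to $\tilde a=a_{j+1}$, where $j\ge1$.

For small $\kappa$, the implicit function theorem gives
\[a=\sigma b\ \text{ on }Z_j,\qquad b=\xi_1-\phi(x,\xi'),\qquad\sigma>0 .\]
Extend $\phi$ and $\sigma$ smoothly to all of phase space, so that $\sigma>0$, and so that $\phi$ and $\sigma-1$ are compactly supported in $\xi'$ and $\xi$ respectively. Put $\gamma=\kappa\chi\gamma_j/\sigma$, so that $\tilde a/\sigma=a/\sigma+\gamma$. For small $\kappa$ we have $\partial_{\xi_1}(b+\gamma)\ge1/2$. Therefore, on all of phase space,
\[b+\gamma=\tilde\sigma\tilde b,\qquad\tilde b=\xi_1-\tilde\phi(x,\xi'),\qquad\tilde\sigma\ge1/2 .\]
For large $|\xi'|$ we have $\tilde\phi=0$ and $\tilde\sigma=1$. For large $|\xi_1|$ we have $\tilde\sigma=(\xi_1-\phi)/(\xi_1-\tilde\phi)$. So $\tilde\sigma-1$ is admissible of order $-1$. Since $\gamma$ is supported in $Z_j$, we have $\1_{\{\tilde a<0\}}-\1_{\{a<0\}}=\1_{\{\tilde b<0\}}-\1_{\{b<0\}}$, and hence
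\begin{equation}\label{vol}
\vol\{\tilde a<0\}-\vol\{a<0\}=\iint(\tilde\phi-\phi)\,dx\,d\xi' .
\end{equation}

Let $\mathcal O(x,\xi)$ be the rotation of $\R^2$ through an angle that belongs to $C_c^\infty(Z_j)$ and equals $\pi/2$ on $\supp\gamma_j$. The matrix $\diag(a/\sigma,b)$ is scalar on $Z_j$, so it commutes with $\mathcal O$ everywhere. Also, $\mathcal O^*\diag(\gamma,0)\mathcal O=\diag(0,\gamma)$. Thus the matrix
\[\mathcal S=\diag(\sigma^{-1/2},1)\,\mathcal O\,\diag(\sigma^{1/2},\tilde\sigma^{-1/2})\]
satisfies
\begin{equation}\label{swap}
\mathcal S^*\diag(\tilde a,b)\,\mathcal S=\diag(a,\tilde b).
\end{equation}

The first row of $\mathcal S-I$ has compact support in $\xi$. The second row has order $-1$ and compact support in $\xi'$. Choose $\varrho$ and $\beta\in C_c^\infty(\{|\xi'|<\varrho\})$ such that $\beta=1$ on the $\xi'$-supports of $\mathcal S-I$, $\phi$ and $\tilde\phi$. Put
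\[T=\diag(1,\beta(hD'))\Op(\mathcal S-I).\]
The entries of $\diag(\tilde a,b)(\mathcal S-I)$ have order zero. So \eqref{prod} shows that
\[(I+T)^*\big(\Op\diag(\tilde a,b)+Kw\big)(I+T)-\Op\diag(a,\tilde b)\]
has its symbol in $S(w)$. By \eqref{err}, there is $K'$ such that
\begin{equation}\label{cong}
(I+T)^*\big(\Op\diag(\tilde a,b)+Kw\big)(I+T)\le\Op\diag(a,\tilde b)+K'w .
\end{equation}

We apply this to $\mathbf u\in C^\infty(\T^n)\oplus\mathcal H_m$, with $m\ge h^{-2}$. The second component $v$ of $(I+T)\mathbf u$ has only frequencies with $|hk'|<\varrho$, and $\|hD_1(T\mathbf u)_2\|\ls\|\mathbf u\|$. Hence its part $z$ orthogonal to $\mathcal H_m$ satisfies
\[\|hD_1z\|\ls\|\mathbf u\|,\qquad\|z\|\ls(mh)^{-1}\|\mathbf u\|\le h\|\mathbf u\| .\]
The operator $hD_1$ commutes with the projection onto $\mathcal H_m$, and $\Op(\phi)$ and $w$ are bounded. So replacing $v$ by $v-z$ changes the form of $\Op(b)+Kw$ by $O(h\|\mathbf u\|^2)$. Since $w\ge h$, this is absorbed by enlarging $K'$, independently of $m$. The modified map takes $C^\infty(\T^n)\oplus\mathcal H_m$ into itself. Therefore \eqref{cong} gives
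\begin{multline*}
\ind(\Op(\tilde a)+Kw)+\ind_{\mathcal H_m}(\Op(b)+Kw)\\
\ge\ind(\Op(a)+K'w)+\ind_{\mathcal H_m}(\Op(\tilde b)+K'w).
\end{multline*}
Take $m$ large and insert \eqref{model}. The terms $m\ell$ cancel, and by \eqref{vol}
\[\ind(\Op(\tilde a)+Kw)\ge\ind(\Op(a)+K'w)+\frac{\vol\{\tilde a<0\}-\vol\{a<0\}}{(2\pi h)^n}-O(h^{1-n}).\]
So $\tilde a$ is good if $a$ is. The number of steps is independent of $h$, and $a_{J+1}=p-1+\kappa\chi$. This completes the proof. \qed

\section{Proof of the optimality results}
\subsection{Proof of Theorem \ref{thm3}}
Choose disjoint balls $B_j=B(x_j,R_j)$ in a compact part of an interior chart. Let $\beta\in C_c^\infty(\{|x|<1\})$, with $0\le\beta\le1$ and $\beta=1$ for $|x|\le1/2$. Fix an integer $k\ge2$ with $2p(1+1/k)<n$, and put $\eta_j=1/\log(j+2)$, $j\ge1$. Choose $0<r_j<R_j/2$ so small that $r_j^{n-2}\le R_j^n$ and $\sum_jr_j^{n-2p(1+1/k)}<\infty$. Let
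\[\phi=1+\sum_j\frac{\eta_j}{r_j}\,\beta\Big(\frac{x-x_j}{r_j}\Big)^k .\]
Set $F=\nabla\phi/\phi$ and $V=\Delta_g\phi/\phi$ on each $B_j$, and set both equal to zero elsewhere. On $B(x_j,r_j)$ we have $|V|+|F|^2\ls r_j^{-2-2/k}$, so $V\in L^p$ and $F\in L^2$. Since $V=\dv F+|F|^2$ on each ball,
\[q_V(u)=\|\nabla u-Fu\|^2\ge0 .\]
This form is closable, because $\nabla-F$ has a densely defined adjoint.

For smooth $u$, the function $v=u/\phi$ lies in $H^1$, and $\|\nabla v\|^2\le q_V(u)$. H\"older's inequality and the Sobolev--Poincar\'e inequality on $B_j$ give
\[\int_{B(x_j,r_j)}|v|^2\ls r_j^2\int_{B_j}|\nabla v|^2+(r_j/R_j)^n\int_{B_j}|v|^2 .\]
Thus $\int_{B_j}(\phi-1)^2|v|^2\ls\eta_j^2\|v\|^2_{H^1(B_j)}$. As $\eta_j\to0$, we get $\|u\|^2\le\eps\|\nabla v\|^2+C_\eps\|v\|^2$ for every $\eps>0$. Taking $\eps=h^2/2$ shows that $N_V(\la)\le\ind(\frac12\|\nabla v\|^2-C_\eps\la^2\|v\|^2)<\infty$.

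The functions $u_j=\phi\,\beta((x-x_j)/2r_j)$ are smooth and have disjoint supports. They satisfy $q_V(u_j)\ls r_j^{n-2}$ and $\|u_j\|^2\gtrsim\eta_j^2r_j^{n-2}$. Hence $N_V(\la)\ge\#\{j:\eta_j\la>C\}\ge e^{c\la}$ for large $\la$. \qed

\subsection{Proof of Theorem \ref{thm4}: sufficiency}
We have $N_W\le N_V\le N_{-V^-}$, and $-V^-$ satisfies \eqref{H}. By Theorems \ref{thm1} and \ref{thm2}, we only need lower bounds for $N_W$.

The minimizer $\phi$ in \eqref{K} satisfies $0\le\phi\le1$. For Lipschitz $u$, testing its Euler--Lagrange equation against $\phi|u|^2$ gives
\[q_{W_\la}(\phi u)=\int\phi^2|\nabla u|^2+\la^2\int\phi(1-\phi)|u|^2 .\]
The case $u=1$ shows that $\int(1-\phi)=h^2\K(\la)$. In general, we get
\begin{equation}\label{gs}
h^2q_{W_\la}(\phi u)-\|\phi u\|^2\le Q(u)+3\int(1-\phi)|u|^2 .
\end{equation}
For (i), repeat the proof of the lower bound in \eqref{glue}, using $\phi\zeta u$ on $M$. Since $\zeta=0$ for $d\le h$, we may replace $W_\la$ by $W$. The measure $\nu$ has mass $O(h+h^2\K(\la))=O(h)$, as required.

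For (ii) in the Neumann case, apply \eqref{gs} to $u\in E_2$ with $Y=M$. The measure has mass $o(h)$, so Proposition \ref{pert} gives the lower bound in \eqref{comp}.

For (ii) in the Dirichlet case, fix $0<\eta<1$. Let $\phi$ be the minimizer in \eqref{K} with $W_\la$ replaced by $W_{\la/\eta}$. The minimum is at most $\K(\la/\eta)=o(\la)$. Apply the corresponding form of \eqref{gs} to $\zeta_\eta u$, where $u\in E_2$ and $\zeta_\eta=\min\{1,(\la d/\eta-1)_+\}$. Since $u=0$ on $\partial M$,
\[\int_{d<2\eta h}|u|^2\ls(\eta h)^2\int_{d<2\eta h}|\nabla u|^2 .\]
Thus $h^2q_W(\phi\zeta_\eta u)-\|\phi\zeta_\eta u\|^2\le Q(u)+r_\nu(u)$, with $\nu(M)\le C\eta h+o(h)$ and $C$ independent of $\eta$. Proposition \ref{pert} gives the lower bound in \eqref{comp} on letting $\eta\to0$. In both cases Ivrii's theorem completes the proof.

\subsection{Proof of Theorem \ref{thm4}: necessity}
Fix an integer $k\ge1$ with $2k+1>n/2$. Let $Z_V=\sum_j(1+h^2\Lambda_j)^{-2k-1}$, where $\Lambda_j$ are the eigenvalues of $q_V$. Choose $\tau<1$ larger than the relative bound of $V^-$, and put $V_1=-V^-/\tau$. Then $V_1$ satisfies \eqref{H}, and $q_V\ge\tau q_{V_1}+(1-\tau)q_W$. Evaluate this on the eigenfunctions of $q_V$. Since $(1+h^2s)^{-2k-1}$ is convex and decreasing in $s$, Jensen's inequality gives $Z_V\le\tau Z_{V_1}+(1-\tau)Z_W$. That is,
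\[(1-\tau)(Z_0-Z_W)\le Z_0-Z_V+\tau(Z_{V_1}-Z_0).\]
Write each $Z$ as an integral of the corresponding counting function. By the assumed Weyl law for $V$, and Theorems \ref{thm1} and \ref{thm2} for $0$ and $V_1$, the right side is $O(\la^{n-1})$ in case (i) and $o(\la^{n-1})$ in case (ii). So it suffices to prove
\begin{equation}\label{nec}
\K(\la)\ls\la^{2-n}(Z_0-Z_W).
\end{equation}

Let $H$ be the Laplacian on $M$ with the given boundary condition, and put $B=(1+h^2H)^{-1}$. Let $B_W\le B$ be the corresponding resolvent of $q_W$, extended by zero if its form domain is not dense. Put $\Theta=B-B_W\ge0$. Jensen's inequality in an eigenbasis of $B_W$ gives $Z_W\le\tr(B^{2k}B_W)$. Hence
\begin{equation}\label{trace}
\tr(B^k\Theta B^k)\le Z_0-Z_W .
\end{equation}
For real $\theta$ in the domain of $H$, the variational formula for $\langle B_Wf,f\rangle$ with $f=B^{-1}\theta$ gives
\begin{equation}\label{var}
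\langle\Theta B^{-1}\theta,B^{-1}\theta\rangle=\min_\phi\Big(\|\theta-\phi\|^2_{H^1_h}+h^2\int W\phi^2\Big),
\end{equation}
where $\phi$ ranges over the real functions in the form domain.

Put $r=h/10$. Let $M_h=M$ in the Neumann case and $M_h=\{d\ge h\}$ in the Dirichlet case. Take a maximal $r$-separated set $\{y_i\}$ in $M_h$, using the intrinsic distance of $M$. Let $\psi$ be a real even Schwartz function with $\psi(0)=1$ and $\supp\hat\psi\subset[-1,1]$. Set
\[\theta_i=\psi(r\sqrt H)\1_{B(y_i,3r)},\qquad g_i=B^{-k-1}\theta_i .\]
By finite propagation speed, $\theta_i=1$ on $B(y_i,2r)$, and $g_i$ is supported within distance $4r$ of $y_i$. Here we use that constants are preserved by the Neumann wave evolution, and that in the Dirichlet case the boundary is not reached. By the spectral theorem, $\|g_i\|^2\ls h^n$. The $g_i$ split into a bounded number of orthogonal families, so
\begin{equation}\label{bess}
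\sum_i\langle\Theta B^{-1}\theta_i,B^{-1}\theta_i\rangle=\sum_i\langle B^k\Theta B^kg_i,g_i\rangle\ls h^n\tr(B^k\Theta B^k).
\end{equation}

Let $\phi_i$ be the minimizer in \eqref{var} for $\theta_i$. Choose Lipschitz functions $0\le\rho_i\le1$ supported in $B(y_i,2r)$, with $|h\nabla\rho_i|\ls1$ and $\sum_i\rho_i=1$ on $M_h$. The function
\[\phi=1-\sum_i\rho_i(\theta_i-\phi_i)\]
equals $\sum_i\rho_i\phi_i$ on $M_h$, and $W_\la$ vanishes outside $M_h$. Inserting $\phi$ in \eqref{K} and using bounded overlap, we find that $h^2\K(\la)$ is at most a constant times the left side of \eqref{bess}. With \eqref{trace}, this proves \eqref{nec}. \qed

\begin{thebibliography}{99}
\bibitem{Ba}M. Baur, Exact Weyl formula for rectifiable Jordan domains, arXiv:2612.01944.
\bibitem{BLP}B. Booss-Bavnbek, M. Lesch and J. Phillips, Unbounded Fredholm operators and spectral flow, Canad. J. Math. 57 (2005), 225--250.
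\bibitem{Co}R. Courant, \"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik, Math. Z. 7 (1920), 1--57.
\bibitem{DDPS}P. G. Dodds, T. K. Dodds, B. de Pagter and F. A. Sukochev, Lipschitz continuity of the absolute value and Riesz projections in symmetric operator spaces, J. Funct. Anal. 148 (1997), 28--69.
\bibitem{DG}J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, Invent. Math. 29 (1975), 39--79.
\bibitem{FL}R. L. Frank and S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, Invent. Math. (2025), arXiv:2407.11808.
\bibitem{FS}R. L. Frank and J. Sabin, Sharp Weyl laws with singular potentials, Pure Appl. Anal. 5 (2023), 85--144.
\bibitem{GK}I. C. Gohberg and M. G. Krein, Theory and Applications of Volterra Operators in Hilbert Space, Amer. Math. Soc., 1970.
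\bibitem{Gr}P. Greiner, An asymptotic expansion for the heat equation, Arch. Rational Mech. Anal. 41 (1971), 163--218.
\bibitem{Ho}L. H\"ormander, The spectral function of an elliptic operator, Acta Math. 121 (1968), 193--218.
\bibitem{HS}X. Huang and C. D. Sogge, Weyl formulae for Schr\"odinger operators with critically singular potentials, Comm. Partial Differential Equations 46 (2021), 2088--2133.
\bibitem{HWZ}X. Huang, X. Wang and C. Zhang, Weyl laws for Schr\"odinger operators on compact manifolds with boundary, arXiv:2409.05252.
\bibitem{HZ}X. Huang and C. Zhang, Pointwise Weyl laws for Schr\"odinger operators with singular potentials, Adv. Math. 410 (2022), 108688.
\bibitem{Iv}V. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, Funct. Anal. Appl. 14 (1980), 98--106.
\bibitem{Iv2}V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients II. Domains with boundaries and degenerations, Comm. Partial Differential Equations 28 (2003), 103--128.
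\bibitem{JMV}B. Jaye, V. Maz'ya and I. Verbitsky, Existence and regularity of positive solutions of elliptic equations of Schr\"odinger type, J. Anal. Math. 118 (2012), 577--621.
\bibitem{JL}R. Jiang and F. Lin, P\'olya's conjecture up to $\epsilon$-loss and quantitative estimates for the remainder of Weyl's law, Comm. Pure Appl. Math. (2026), e70058.
\bibitem{KTZ}H. Koch, D. Tataru and M. Zworski, Semiclassical $L^p$ estimates, Ann. Henri Poincar\'e 8 (2007), 885--916.
\bibitem{Me}R. Melrose, Weyl's conjecture for manifolds with concave boundary, Proc. Sympos. Pure Math. 36 (1980), 257--274.
\bibitem{NS}Yu. Netrusov and Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, Comm. Math. Phys. 253 (2005), 481--509.
\bibitem{Se1}R. Seeley, A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$, Adv. Math. 29 (1978), 244--269.
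\bibitem{Se2}R. Seeley, An estimate near the boundary for the spectral function of the Laplace operator, Amer. J. Math. 102 (1980), 869--902.
\bibitem{SS}H. Smith and C. D. Sogge, On the $L^p$ norm of spectral clusters for compact manifolds with boundary, Acta Math. 198 (2007), 107--153.
\bibitem{TW}Q. Tang and Z. Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, arXiv:2610.13139.
\bibitem{Zw}M. Zworski, Semiclassical Analysis, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
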